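\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}

\begin{document}

\hfill MSC 20D60, 20D10, 20D45

\bigskip

\begin{center}
{\bf {\large Element orders, fixed-point-free automorphisms\\ and the Fitting height}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\bf Abstract} {\it We prove that a finite solvable group of Fitting height $h$ has an element whose order is a product of at least $(h-1)/5$ primes, repetitions allowed. We also prove that if a finite solvable group has a fixed-point-free automorphism whose order is a product of $\ell$ primes, then its Fitting height is at most $3\ell$, and at most $\ell$ if the automorphism has odd order. No coprimeness is assumed. This gives the linear bound conjectured by Dade for all cyclic fixed-point-free groups of automorphisms, and the best possible bound for those of odd order.}

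\bigskip

\section{Introduction}

For a finite group $G$ we write $\omega(G)$ for its {\it spectrum}, that is, the set of orders of its elements, and $\pi(G)$ for the set of primes in $\omega(G)$. If $G$ is solvable, $h(G)$ is its Fitting height. Let $\sigma(G)$ be the largest number of distinct primes dividing a member of $\omega(G)$. Let $\Omega(n)$ be the number of prime factors of $n$ counted with multiplicities, and put
$$\tau(G)=\max\{\Omega(n)\mid n\in\omega(G)\}.$$

The problem of recognition by spectrum is now solved for simple groups \cite{GSV}, and much of the current work concerns direct products, such as $J_4\times J_4$ \cite{GM} and the powers of $L_n(2)$ \cite{YGSV}. In such work one has to restrict the solvable sections of a group about which nothing but the spectrum is known. The proof of I.~B.~Gorshkov and N.~V.~Maslova \cite{GM} does this with tools of two kinds. The present paper establishes a general theorem of each kind.

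Tools of the first kind bound the structure of a solvable group by the arithmetic of its element orders. The number $|\pi(G)|$ was bounded in terms of $\sigma(G)$ by G.~Higman \cite{Higman} for $\sigma(G)=1$ and by J.~Zhang \cite{Zhang} in general. In 1995 T.~M.~Keller \cite{Keller} obtained a linear bound, and by \cite{BKT} one has $|\pi(G)|\le 5\sigma(G)$. The Fitting height is not bounded in terms of $\sigma(G)$, so here multiplicities must be counted. The theorem of P.~Hall and G.~Higman \cite{HH} bounds each $p$-length linearly in $\tau(G)$. Together with Keller's theorem, it bounds $h(G)$ quadratically in $\tau(G)$, and we know of no better estimate in the literature. Our first result is a linear bound.

\begin{theorem}\label{t1}
If $G$ is a finite solvable group, then $h(G)\le 5\tau(G)+1$. If $|G|$ is odd, then $h(G)\le 3\tau(G)+1$.
\end{theorem}

In particular, the Fitting height is at most logarithmic in the largest element order.

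Tools of the second kind deal with the fixed-point-free actions forced by missing element orders. For an automorphism of prime order these are the nilpotency theorem of J.~G.~Thompson \cite{Thompson} and statements of Hall--Higman type such as \cite[Lemma~2]{GM}. Now let a group $G$ have a fixed-point-free automorphism of arbitrary order $n$. Then $G$ is solvable \cite{Rowley}, and it is a long-standing conjecture that $h(G)\le\Omega(n)$. T.~R.~Berger \cite{Berger} proved this for $n$ coprime to $|G|$. Without coprimeness, E.~C.~Dade \cite{Dade} obtained in 1969 a bound exponential in $\Omega(n)$, valid more generally for Carter subgroups, and conjectured that a linear bound holds. E.~Jabara \cite{Jabara} proved that $h(G)\le 7\Omega(n)^2$. G.~Ercan and \.I.~\c{S}.~G\"ulo\u{g}lu \cite{EG} proved that $h(G)\le 2\Omega(n)$ when $|G|$ is odd. We prove a linear bound in all cases, and the exact bound when $n$ is odd.

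\begin{theorem}\label{t2}
If a finite solvable group $G$ has a fixed-point-free automorphism of order $n$, then $h(G)\le 3\Omega(n)$. If $n$ is odd, then $h(G)\le\Omega(n)$.
\end{theorem}

Our arguments leave two questions open.

\medskip

\noindent{\bf Problem 1.} {\it What is the limit superior of $h(G)/\tau(G)$ over finite solvable groups $G$ as $h(G)\to\infty$}?

\medskip

\noindent{\bf Problem 2.} {\it Does the bound $h(G)\le\Omega(n)$ of Theorem~\ref{t2} hold for even $n$}?

\medskip

Let a group $X$ act on $G$. An {\it $X$-tower of height $h$} in $G$ is a sequence $P_1,\dots,P_h$ of non-trivial $X$-invariant subgroups such that $P_i$ is a $p_i$-group for a prime $p_i$, $P_i$ normalizes $P_j$ whenever $i<j$, and
$$p_i\ne p_{i+1},\qquad [P_{i+1},P_i]=P_{i+1}\qquad(1\le i<h).$$
For $X=1$ we speak simply of a tower. Theorem~\ref{t2} is deduced from the following statement, and Theorem~\ref{t1} from the lemmas used to prove it.

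\begin{prop}\label{main}
Let $X$ be a cyclic group of odd order and $P_1,\dots,P_h$ an $X$-tower. Let $I$ be a set of indices containing every $i$ with $p_i=2$. If $C_{P_i}(X)=1$ for all $i\in I$, then $|I|\le\Omega(|X|)$.
\end{prop}

The proof descends the tower and keeps a module on which the minimal polynomial of a generator of $X$ has the largest, or almost the largest, possible degree. Towers, in slightly different forms, are due to Dade \cite{Dade} and A.~Turull \cite{Turull}; for the deletion of terms from a tower see also \cite{CJS}. The counting argument of Lemma~\ref{count} goes back to the proof of \cite[Theorem~B]{HH}.

\medskip

\noindent{\bf Remark.} Both theorems have the right order of growth, and the second bound of Theorem~\ref{t2} is exact, as the following standard examples show. An iterated wreath product of $h$ groups of distinct prime orders has Fitting height $h$ and $\tau\le h$. Next, let $X=K_0>K_1>\dots>K_\ell=1$ be a composition series of a cyclic group of order $n$. Put $G_0=1$ and $G_i=M_i\rtimes G_{i-1}$. Here $M_i$ is the module for $G_{i-1}X$ induced from a linear character of the central subgroup $K_{i-1}$ with kernel $K_i$, over $\mathbb F_r$ for a new prime $r\equiv1\pmod n$. Then $C_{G_\ell}(X)=1$ and $h(G_\ell)=\ell=\Omega(n)$.

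\section{Preliminaries}

All groups are finite. Basic facts on coprime action and Clifford theory are used without comment; see \cite{Gorenstein}. We write $n_p$ and $n_{p'}$ for the $p$-part and the $p'$-part of $n$. For an $\mathbb F_p$-space $V$, we denote by $\widetilde V$ its extension to the algebraic closure of $\mathbb F_p$. A {\it weight} of an abelian group on a module is a linear character with a non-zero eigenspace. The weights of an elementary abelian $p$-group $B$ are regarded as elements of $B^*={\rm Hom}(B,\mathbb F_p)$ and written additively. The degree of the minimal polynomial of an operator $y$ is denoted by $\deg y$.

Two further facts will be needed. If $N\unlhd H$ and $H/N$ is cyclic, then an irreducible $H$-module over an algebraically closed field is multiplicity-free on restriction to $N$. A fixed-point-free automorphism is fixed-point-free on every invariant section, and it normalizes a Sylow $p$-subgroup of every invariant subgroup \cite[Section~10.1]{Gorenstein}.

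\begin{lem}[{\rm See \cite{Turull}}]\label{turull}
If a solvable group $A$ acts on a solvable group $H$ of coprime order, then $h(H)\le 2\Omega(|A|)+h(C_H(A))$.
\end{lem}

\begin{lem}[{\rm See \cite{Bry}}]\label{bry}
If a Sylow $2$-subgroup of a solvable group $G$ has exponent $2^e$, then the $2$-length of $G$ is at most $e$.
\end{lem}

Given an $X$-tower, put $A_h=P_h$ and $A_i=P_i/C_{P_i}(A_{i+1})$ for $i<h$. These groups are non-trivial, and $A_i$ acts faithfully on $A_{i+1}$, hence also on $M_{i+1}=A_{i+1}/\Phi(A_{i+1})$. We call the tower {\it reduced} if $\Phi(A_1)=1$ and, for $i>1$, both $A_{i-1}$ and $A_i$ centralize $\Phi(A_i)$.

\begin{lem}\label{tower}
Let $X$ act on a solvable group $G$.

$(1)$ If $X$ is trivial or is generated by a fixed-point-free automorphism, then $G$ has an $X$-tower of height $h(G)$.

$(2)$ The height of a tower is at most $h(G)$, and the number of its terms with $p_i=p$ is at most the $p$-length of $G$.

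$(3)$ If an $X$-tower of height $h$ has $t$ terms of even order, then the product of the remaining terms contains an $X$-tower of height at least $h-2t$.

$(4)$ Every $X$-tower contains, term by term, a reduced $X$-tower.
\end{lem}

\begin{proof}
(1) By induction on $h=h(G)$ we find a tower with $P_h\le F=F(G)$. For $h=1$ take a Sylow subgroup. Otherwise take such a tower $P_1^*,\dots,P^*_{h-1}$ in $G/F$. For $i=h-1,\dots,1$ choose an $X$-invariant Sylow $p_i$-subgroup $P_i$ in the group of those elements of the preimage of $P_i^*$ which normalize $P_{i+1},\dots,P_{h-1}$. By the Frattini argument $P_i$ maps onto $P_i^*$. Replace successively $P_2$ by $[P_2,P_1]$, $P_3$ by $[P_3,P_2]$, and so on; the images do not change. The subnormal subgroup $P_{h-1}F$ is larger than $F$, so it is not nilpotent. Hence $P_h=[O_r(F),P_{h-1}]\ne1$ for some prime $r\ne p_{h-1}$.

(2) If a normal subgroup $N$ contains $P_i$, then $P_{i+1}$ and all later terms lie in the nilpotent residual of $N$. If moreover $p_i=p$, they lie in $O^p(O^{p'}(N))$. Both assertions follow.

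(3) Let $u\in P_i$ centralize $A_j$, where $j>i+1$. Then $[P_{j-1},u]$ centralizes $A_j$, so $u$ centralizes $A_{j-1}$. Thus an element of $P_i$ with non-trivial image in $A_i$ acts non-trivially on every later $A_j$. Delete the terms of even order, and then one term from each pair of neighbours with the same prime. This leaves indices $i_1<\dots<i_k$ with $k\ge h-2t$. The groups $R_1=P_{i_1}$, $R_{j+1}=[P_{i_{j+1}},R_j]$ have non-trivial images in the corresponding groups $A_{i_j}$, and they form an $X$-tower.

(4) Take a subtower with $\prod|P_i|$ minimal, and let $D$ be the preimage of $\Phi(A_i)$ in $P_i$. Put $R_i=[D,P_{i-1}]$ if $i>1$, and $R_i=D$ if $i=1$. If $R_i$ had a non-trivial image in $A_i$, we would get a smaller tower on replacing $P_i$ by $R_i$ and the later terms by $R_{j+1}=[P_{j+1},R_j]$. So $\Phi(A_1)=1$, and $A_{i-1}$ centralizes $\Phi(A_i)$ for $i>1$. Then so does $[A_i,A_{i-1}]=A_i$.
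\end{proof}

\begin{lem}\label{count}
Let $P$ be a $p$-group with $\Phi(P)\le Z(P)$, and let $W$ be an irreducible $P$-module over an algebraically closed field of characteristic other than $p$. Let $E$ be the quotient of $P$ by the subgroup of elements acting as scalars. Suppose that $y\in GL(W)$ normalizes the image of $P$, that $y^n$ centralizes $E$, and that $|[E,y^k]|\ge M$ for $0<k<n$.

$(1)$ If $M\ge(n-1)^2$, then $\deg y\ge n-1$. If $M>(n-1)^2$, then $\deg y\ge n$.

$(2)$ Suppose that $y^n$ is a scalar multiple of the operator of an element $w\in P$ with non-trivial image in $E$. If $M\ge p^2n(n-1)$, then $\deg y\ge np$.
\end{lem}

\begin{proof}
For $v\in E$ let $e_v$ be the operator of a representative of $v$. These operators span ${\rm End}(W)$. They are eigenvectors for conjugation by $P$ with distinct characters, so they form a basis, and $(\dim W)^2=|E|$. Conjugation by $y$ permutes the lines spanned by the $e_v$. Hence the dimension $d$ of the centralizer of $y$ in ${\rm End}(W)$ is at most the number of $\langle y\rangle$-orbits on the set $E_0$ of those $v$ for which $e_v$ commutes with $y^n$. Therefore
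$$d\le\frac1n\Bigl(|E_0|+\frac{(n-1)|E|}{M}\Bigr),$$
where the second summand is absent if $n=1$.

On the other hand, $d$ is the sum of the squares of the parts of the partitions conjugate to the Jordan types of $y$ at its eigenvalues. There are $\deg y$ such parts and their sum is $\dim W$. So $d\ge|E|/\deg y$. Now (1) follows from $|E_0|\le|E|$, and (2) from $|E_0|=|E|/p$.
\end{proof}

\section{Proof of Proposition~\ref{main}}\label{s3}

Throughout this section $P_1,\dots,P_h$ is a reduced $X$-tower and $X=\langle x\rangle$ has odd order.

An {\it $i$-pair} $(Q,V)$ consists of an $X$-invariant subgroup $Q$ of $A_{i-1}$ and an irreducible $QX$-submodule $V$ of $M_i$ with $[V,Q]\ne0$. For $i=1$ we take $Q=1$ and any irreducible $X$-submodule $V$ of $A_1$. Put $p=p_i$, and let $\overline V$ be an irreducible summand of $\widetilde V$. The other summands are Galois conjugate to $\overline V$, so the choice does not matter below. Let $K$ be the subgroup of elements of $X$ acting on $\overline V$ as scalars, and put
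$$C=C_X(V)\le K,\qquad m_0=|X:K|,\qquad N=|X:C|.$$
Then $x^{m_0}$ acts on $\overline V$ as a scalar $a$ of order $N/m_0$, which is prime to $p$. We say that the pair is

\smallskip

{\it full} if the minimal polynomial of $x$ on $\overline V$ is $T^{m_0}-a$;

{\it almost full} if $p$ is odd and this polynomial is $(T^{m_0}-a)/(T^{m_0/n_0}-b)$ for some scalar $b$ and some divisor $n_0\ge9$ of $m_0$.

\smallskip

For $i>1$ let $P=[\widehat V,Q]$, where $\widehat V$ is the preimage of $V$ in $A_i$. For $i=1$ let $P=V$. The subgroup $Z=P\cap\Phi(A_i)$ is central in $P$ and centralized by $Q$, and $P/Z\cong V$. If $P$ is abelian, then $Z=1$ by coprime action.

The group $C$ centralizes $P$. Indeed, for $i>1$ the subgroup $[C,Q]$ of $Q$ centralizes $V$ and $Z$, hence $P$. Also $[P,C,Q]=1$. By the three subgroups lemma, $C$ centralizes $[Q,P]=P$.

Let $B\le A_i$ be $X$-invariant. An irreducible $BX$-submodule $U$ of $\widetilde M_{i+1}$ is isomorphic to a summand of $\widetilde{V^+}$ for some irreducible submodule $V^+$ of $M_{i+1}$. If $B$ acts on $U$ non-trivially, we say that $U$ {\it defines} the $(i+1)$-pair $(B,V^+)$. The objects attached to this pair are denoted by $K^+$, $C^+$, $P^+$.

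In Lemmas~\ref{weight}--\ref{step} we assume that $i<h$ and that $(Q,V)$ is a full or almost full $i$-pair.

\begin{lem}\label{weight}
Let $B$ be an $X$-invariant abelian subgroup of $A_i$, and let $\nu$ be a non-trivial weight of $B$ on $\widetilde M_{i+1}$ with stabilizer $Y$ in $X$. Let $v$ be an eigenvector for $Y$ of weight $\nu$. Then the span of the vectors $vx^k$ defines a full $(i+1)$-pair with $K^+=Y$.
\end{lem}

\begin{proof}
The vectors $vx^k$ with $0\le k<|X:Y|$ have distinct weights. So their span is irreducible, and $\deg x=|X:Y|$ on it. The group $Y$ acts on it by scalars.
\end{proof}

\begin{lem}\label{abelian}
Suppose that $P$ is abelian. Then $P$ has an $X$-submodule $B\cong\mathbb F_p[T]/(g^e)$, with $x$ acting as $T$, where $g$ is irreducible with roots of order $N_{p'}$ and $e>N_p/p$. If the pair is full, one can take $e=N_p$. Moreover, some weight $\lambda$ of $B$ on $\widetilde M_{i+1}$ generates the module $B^*$ and has stabilizer $C$.
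\end{lem}

\begin{proof}
For the existence of $B$ we need a root of order $N_{p'}$ and of suitable multiplicity of the minimal polynomial of $x$ on $\overline V$. Since $a$ has order $N/m_0$, the polynomial $T^{m_0}-a$ has a root $\xi$ of order $N_{p'}$, and its multiplicity is $N_p$. This settles the full case.

Let the pair be almost full. If $p$ divides $n_0$, the multiplicity of $\xi$ is still at least $N_p-N_p/p>N_p/p$. Otherwise take a prime $s$ dividing $n_0$ and a root of unity $\eta$ of order $(m_0)_s$. As $s$ is odd, one of $\xi\eta$, $\xi\eta^{-1}$ has order $N_{p'}$; call it $\xi'$. Both $\xi$ and $\xi'$ are roots of $T^{m_0}-a$. Since $\eta^{m_0/n_0}\ne1$, at most one of them is a root of $T^{m_0/n_0}-b$, and the other has multiplicity $N_p$.

The module $B$ is uniserial and faithful for $X/C$. Since $B$ acts faithfully on $M_{i+1}$, some weight $\lambda$ is non-trivial on the socle of $B$. It generates $B^*$, so its stabilizer is $C_X(B)=C$.
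\end{proof}

Now let $P$ be nonabelian. Fix a non-trivial weight $\zeta$ of the elementary abelian group $P'$ on $\widetilde M_{i+1}$, and let $Y$ be its stabilizer in $X$. The rule $(u,v)\mapsto\zeta([u,v])$ defines a non-zero $QY$-invariant alternating form on $V$, also denoted by $\zeta$. Let $E$ be the quotient of $V$ by its radical. Put
$$c=|(Y\cap K):C|,\qquad m=|Y:(Y\cap K)|,\qquad n=cm=|Y:C|.$$

\begin{lem}\label{support}
For every $y\in Y\setminus C$ we have $|[E,y]|\ge(n-1)^2$. The inequality is strict in each of the following cases{\rm:}

$(i)$ $p$ is odd{\rm;}

$(ii)$ $c=1${\rm;}

$(iii)$ $K\le Y$ and $C_{P'}(X)=1$.

\noindent If the pair is full, $c=1$ and $|Q|$ is odd, then $|[E,y]|\ge p^{4n/3}$.
\end{lem}

\begin{proof}
The $QY$-module $\widetilde E$ is completely reducible and self-dual. Let $U$ be an irreducible summand; we may regard it as a submodule of $\overline V$. The group $Y\cap K$ acts on $U$ by a character $\beta$ with kernel $C$. Let $J_\beta$ be the $Y$-module induced from $\beta$; it has dimension $m$.

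The module $\overline V$ is the sum of the $Ux^k$, and these are isomorphic $Y$-modules. So a generator of $Y$ has the same minimal polynomial on $U$ as on $\overline V$. Its degree is at least the degree of $x$ on $\overline V$ divided by $|X:YK|$. Consequently:

\smallskip

$(*)$ if the pair is full, then $U$ contains $J_\beta$; if it is almost full, then $U$ contains a quotient of $J_\beta$ of dimension at least $8m/9$.

\smallskip

This argument applies to any subgroup of $X$ containing $C$ in place of $Y$.

Let $o$ be the order of $y$ modulo $C$. If $(o,c)>1$, then a power of $y$ acts on $J_\beta$ as a non-trivial scalar, and $\dim[J_\beta,y]=m$. Otherwise $J_\beta$ is free over $\langle y\rangle C/C$, and $\dim[J_\beta,y]=m(1-1/o)\ge2m/3$.

Suppose first that the pair is full. Let $d$ be the largest number of modules of the form $J_\beta$ whose direct sum lies in $\widetilde E$, and put $L=p^d$. Then $|[E,y]|\ge L^{2m/3}$, and $|[E,y]|\ge L$ if $m=1$.

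\smallskip

{\it Case $c=1$.} If $|Q|$ is odd, then $QY$ has odd order. Its non-trivial irreducible module $U$ is then not self-dual, so $d\ge2$. This proves the last assertion. As $p=2$ implies that $|Q|$ is odd, we always have $L\ge3$. Finally, $3^{2m/3}>(m-1)^2$ for odd $m\ge3$.

\smallskip

{\it Case $c>1$.} The set of characters $\beta$ occurring in $\widetilde E$ is closed under inversion and $p$th powers. Let $2d_0$ be the order of the subgroup $\langle p,-1\rangle$ of $(\mathbb Z/c\mathbb Z)^\times$, and put $f=p^{d_0}$. Then $L\ge f^2$ and $f\equiv\pm1\pmod c$.

If $L\ge(c+1)^2$, the strict inequality holds: this is clear for $m=1$, and $(c+1)^{2m/3}>cm$ for $m\ge3$. Otherwise $f=c-1$, and so $p=2$. In this situation:

if $m=1$, then $|[E,y]|\ge(c-1)^2=(n-1)^2$;

if $m\ge3$ and $c\ge5$, we use $(c-1)^{2m/3}>cm-1$;

if $m=c=3$, then $3$ divides $o$ and $|[E,y]|\ge4^3=(n-1)^2$;

if $m\ge5$ and $c=3$, then $\dim[J_\beta,y]\ge4m/5$, and we use $2^{4m/5}>3m-1$.

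\smallskip

It remains to treat $(iii)$ with $c>1$. We show that $\widetilde E$ contains $J_\beta\oplus J_\beta$ for each $\beta$ that occurs. This suffices, since then $L\ge f^4\ge(c+1)^2$.

The sum of the distinct $X$-conjugates of $\zeta$ is an $X$-invariant element of $(P')^*$, so it is zero. Let $\psi$ be an irreducible $QK$-submodule of $\widetilde E$ on which $K$ acts by $\beta$. The $\psi$-homogeneous component of $\widetilde V$ is not in the radical of $\zeta$. Hence it is not in the radical of some other conjugate of $\zeta$. This means that $\psi^u$ occurs in $\widetilde E$ for some $u\in X\setminus Y$. The group $K$ acts on $\psi^u$ by $\beta$ as well.

If $\psi$ and $\psi^u$ are not $Y$-conjugate, they lie in different irreducible $QY$-summands, and $(*)$ gives two copies of $J_\beta$. Otherwise the stabilizer $X_\psi$ of the isomorphism type of $\psi$ is not contained in $Y$. Put $Y_1=YX_\psi>Y$. An irreducible $QY$-summand $U$ of $\widetilde E$ containing $\psi$ embeds in an irreducible $QY_1$-submodule $U_1$ of $\widetilde V$. On restriction to $QK$, both $U$ and $U_1$ are the multiplicity-free sum of the members of the orbit $\psi^Y=\psi^{Y_1}$. So $U\cong U_1$ as $QY$-modules. By $(*)$ applied to $Y_1$, the module $U$ contains $|Y_1:Y|$ copies of $J_\beta$.

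\smallskip

Finally, let the pair be almost full, so that $p$ is odd. If $m<9$, the quotient in $(*)$ is $J_\beta$ itself, and the argument above gives the strict inequality. If $m\ge9$, the same count of summands gives $|[E,y]|\ge L^{5m/9}$, where $L=3$ for $c=1$ and $L=(c+1)^2$ for $c>1$. It remains to note that $3^{5m/9}>(m-1)^2$ and $(c+1)^{5m/9}>cm$ for $m\ge9$.
\end{proof}

\begin{lem}\label{step}
Assume that $p$ is odd or $C_{A_i}(X)=1$. Then one of the following holds.

$(1)$ There is a full $(i+1)$-pair with $K^+=C$.

$(2)$ We have $p=2$ and $\Omega(|K:C|)\ge2$. Moreover, there is either a full $(i+1)$-pair with $K^+>C$ and $|K^+:C|$ prime, or an almost full $(i+1)$-pair with $K^+=C$.
\end{lem}

\begin{proof}
If $P$ is abelian, then (1) holds by Lemmas~\ref{abelian} and~\ref{weight}. Let $P$ be nonabelian. Take an irreducible $P$-submodule $\chi$ of $\widetilde M_{i+1}$ on which $P'$ acts by $\zeta$, and let $Y_0$ be the stabilizer in $X$ of its isomorphism type. Then $C\le Y_0\le Y$. Put $j=|X:Y_0|$, $n'=|Y_0:C|$ and $y=x^j$.

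Let $W$ be an irreducible $PY_0$-submodule of the $\chi$-homogeneous component. It is irreducible for $P$, and $C$ acts on it by scalars. The quotient of $P$ by the elements acting on $W$ as scalars is $E$. The module
$$U=W\oplus Wx\oplus\dots\oplus Wx^{j-1}$$
is irreducible for $PX$. If $\mu(T)$ is the minimal polynomial of $y$ on $W$, then that of $x$ on $U$ is $\mu(T^j)$.

If $\deg\mu=n'$, then $U$ defines a pair as in (1). Suppose that $\deg\mu<n'$. By Lemmas~\ref{count}(1) and~\ref{support} we have $Y_0=Y$, $\deg\mu=n-1$, $p=2$, $c>1$ and $K\not\le Y$. Thus $C<Y\cap K<K$.

If $n$ is prime, we apply Lemma~\ref{weight} to $B=P'$ and $\nu=\zeta$, and get a full pair with $K^+=Y$. If $n$ is composite, then $n\ge9$, the prime $p_{i+1}$ is odd, and $\mu$ has the form $(T^n-a')/(T-b')$. So $U$ defines an almost full pair. Here $K^+=C$, because $\deg x>|X:C|/2$ on $U$.
\end{proof}

We now prove Proposition~\ref{main}. By Lemma~\ref{tower}(4) we may assume that the tower is reduced. For $i\in I$ we have $C_{A_i}(X)=1$. Put $t_i=|I\cap\{1,\dots,i\}|$. We claim that for each $i$ there is an $i$-pair which is
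$$\text{full with }\ \Omega(|X:K|)\ge t_{i-1},\quad\text{or almost full with }\ \Omega(|X:K|)\ge t_{i-1}+1.$$

Any such pair satisfies $\Omega(|X:C|)\ge t_i$. This needs proof only when the pair is full and $i\in I$. In that case $K\ne C$, for otherwise the minimal polynomial would be $T^{m_0}-1$ and $x$ would have a non-zero fixed vector in $V$. So the claim for $i=h$ gives the proposition.

Every $1$-pair is full, which starts the induction. Given a suitable $i$-pair with $i<h$, apply Lemma~\ref{step}. In case (1) the new pair is as required. In case (2) we have $i\in I$ and $\Omega(|X:C|)\ge t_{i-1}+2=t_i+1$. Hence either of the two possible new pairs is as required. \qed

\section{Proofs of Theorems}

\noindent{\bf Proof of Theorem~\ref{t2}.} Let $X$ be generated by the given automorphism. By Lemma~\ref{tower}(1) there is an $X$-tower of height $h=h(G)$. If $n$ is odd, Proposition~\ref{main} with $I=\{1,\dots,h\}$ gives $h\le\Omega(n)$.

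In general write $X=X_2\times X_{2'}$, where $|X_2|=n_2$. Let $t$ be the number of terms of even order in the tower. If $P_i$ is such a term, then $C_{P_i}(X_{2'})=1$, since otherwise the $2$-group $X_2$ would have a non-trivial fixed point in the $2$-group $C_{P_i}(X_{2'})$. Proposition~\ref{main} for $X_{2'}$ gives $t\le\Omega(n_{2'})$.

The product $H$ of the other terms is an $X$-invariant group of odd order, and $h(H)\ge h-2t$ by Lemma~\ref{tower}(2) and~(3). The cyclic group $X_{2'}$ is fixed-point-free on $C_H(X_2)$, so $h(C_H(X_2))\le\Omega(n_{2'})$ by the odd case. Now Lemma~\ref{turull} yields
$$h\le h(H)+2t\le2\Omega(n_2)+3\Omega(n_{2'})\le3\Omega(n).\eqno\qed$$

\medskip

We turn to Theorem~\ref{t1}. Until further notice, $G$ is a solvable group of odd order and $P_1,\dots,P_h$ is a reduced tower in $G$ with $h=h(G)$.

An element $x\in P_1\cdots P_{i-1}$ acts by conjugation on $A_{i-1},A_i,\dots,A_h$. The definition of an $i$-pair and the proofs of Lemmas~\ref{weight}--\ref{step} use no other actions, so they apply to $X=\langle x\rangle$. From now on the element $x$ is part of the data of a pair, and we change it as we descend the tower. Call $\Omega(|X:C|)$ the {\it length} of the pair. It never exceeds $\tau(G)$.

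\begin{lem}\label{gain1}
Let $(Q,V)$ be a full $i$-pair, where $i<h$. If $K=C$ and $P$ is nonabelian, then there is a full $(i+1)$-pair of greater length.
\end{lem}

\begin{proof}
Keep the notation of the proof of Lemma~\ref{step}. The minimal polynomial of $x$ on $V$ is $T^N-1$. So $1+x+\dots+x^{N-1}$ is non-zero on $V$, and there is $u\in P$ such that $(ux)^N=wx^N$, where $w\in P$ has a non-zero $X$-invariant image in $V$. This image is not in the radical of $\zeta$. Indeed, otherwise it would lie in the radicals of all conjugates of $\zeta$, whose intersection is a proper submodule of the irreducible module $V$.

Lift $u$ to $P_i$ and put $x'=ux$. The element $y'=(x')^j$ preserves $W$ and acts on $E$ as $y$ does. Its $n'$th power acts on $W$ as a scalar multiple of $w$. By Lemma~\ref{support}, for $0<k<n'$ we have
$$|[E,y^k]|\ge p^{4n'/3}\ge p^2n'(n'-1),$$
because $p$ and $n'$ are odd. Lemma~\ref{count}(2) gives $\deg y'\ge n'p$ on $W$, while $(y')^{n'p}$ is a scalar there. Hence the minimal polynomial of $x'$ on $U$ has the form $T^{Np}-a'$. Thus $U$ defines a full pair for $x'$ of length at least $\Omega(N)+1$.
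\end{proof}

\begin{lem}\label{gain2}
Let $(Q,V)$ be a full $i$-pair, where $i\le h-2$. If $P$ is abelian, then there is a full $(i+1)$-pair or a full $(i+2)$-pair of greater length.
\end{lem}

\begin{proof}
Take $B$ and $\lambda$ as in Lemma~\ref{abelian}, with $e=N_p$. Lemma~\ref{weight} gives a full pair $(B,V^+)$ with $K^+=C$. If $C^+<C$, this pair has greater length. If $C^+=C$ and $P^+$ is nonabelian, we apply Lemma~\ref{gain1}. So assume that $C^+=C$ and $P^+\cong V^+$.

Put $\overline X=X/C$ and $\Sigma=1+x+\dots+x^{N-1}$. Elements of $\overline X$ of prime order other than $p$ are fixed-point-free on $B$. Both $B$ and $B^*$ are free modules over the Sylow $p$-subgroup of $\overline X$.

The set of weights of $P^+$ on $\widetilde M_{i+2}$ is a subset of $D=(P^+)^*$. It is invariant under $X$, and also under $B$, because the preimage of $B$ in $P_i$ acts on $M_{i+2}$. Let $\nu$ be a non-zero weight and $O$ its $B$-orbit.

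\smallskip

{\it Claim: some $\nu'\in O$ has trivial stabilizer in $\overline X$ and satisfies $\nu'\Sigma\ne0$.}

\smallskip

Write $\nu=\sum_{\mu\in S}\nu_\mu$, where $S\subseteq B^*$ and $\nu_\mu\in\widetilde D$ is a non-zero vector of weight $\mu$ for $B$. Each $\mu\in S$ has the form $t\lambda x^k$ with $t\in\mathbb F_p^\times$. In particular, $\mu$ generates $B^*$ and has trivial stabilizer in $\overline X$, so $\nu_\mu\Sigma\ne0$. The stabilizer of $\nu$ in $B$ is $B_0=\bigcap_{\mu\in S}\ker\mu$, and we identify $O$ with $B/B_0$. The function $F(b)=(\nu b)\Sigma$ on $B/B_0$ is a combination of the characters in $S$ with the non-zero vector coefficients $\nu_\mu\Sigma$. So $F\ne0$, and $S$ is determined by $F$.

Suppose that an element $y\in\overline X$ of prime order fixes a point of $O$. Then $y$ normalizes $B_0$ and preserves $O$, and its fixed points form a coset of $C_{B/B_0}(y)$. If $|y|\ne p$, this coset is a single point. That point is fixed by every element of $\overline X$ preserving $O$, since $\overline X$ is abelian. Hence the points of $O$ with non-trivial stabilizer, if there are any, are exactly the fixed points of one element $y$ of prime order.

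If the claim is false, $F$ is supported on a coset of $C_{B/B_0}(y)$. Then $S$ is invariant under addition of any character of $B/B_0$ which is trivial on $C_{B/B_0}(y)$. If $|y|\ne p$, this gives $0\in S$, a contradiction. If $|y|=p$, it gives $\mu(1+(y-1)^2)\in S$ for $\mu\in S$. Since $\mu$ generates $B^*$, the operator $1+(y-1)^2$ on $B^*$ equals $tx^k$ for some $t$ and $k$. This operator is unipotent, so it equals a $p$-element of $\overline X$. By freeness, $y^2-2y+2$ is then a group element in the group algebra over $\mathbb F_p$. This is impossible for $p\ge3$, and the claim is proved.

\smallskip

Choose $u\in P^+$ such that $w=u\Sigma$ is not in the kernel of $\nu'$. Lift $u$ to $P_{i+1}$ and put $x'=ux$. Then $x'$ acts on $P^+$ as $x$ does, and $(x')^N$ acts on $M_{i+2}$ as $wx^N$. Let $v\in\widetilde M_{i+2}$ be an eigenvector for $x^N$ of weight $\nu'$. It is an eigenvector for $(x')^N$ with a different eigenvalue, so one of the two eigenvalues is not $1$. Apply Lemma~\ref{weight} to $P^+$, $\nu'$, $v$ and the corresponding one of $x$, $x'$. We get a full $(i+2)$-pair in which the scalar subgroup has index $N$ and acts non-trivially. Its length exceeds $\Omega(N)$.
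\end{proof}

\noindent{\bf Proof of Theorem~\ref{t1}.} First let $|G|$ be odd; we may assume that $h\ge2$. Take $x\in P_1$ with non-trivial image in $A_1$, and apply Lemma~\ref{weight} to the subgroup generated by this image. This gives a full $2$-pair of length at least $1$.

Suppose that we have a full $i$-pair of length $l$, where $i+3\le h$. By Lemma~\ref{step} there is a full $(i+1)$-pair with $K^+=C$. If $C^+<K^+$, its length exceeds $l$. Otherwise its length is $l$, and Lemma~\ref{gain1} or Lemma~\ref{gain2} applies to it. In all cases we find a full $i'$-pair of length greater than $l$ with $i'\le i+3$.

By induction, if $h\ge3k-1$, there is a pair of length at least $k$, and so $\tau(G)\ge k$. Hence $h\le3\tau(G)+1$.

Now let $G$ be any solvable group. Take a tower of height $h(G)$, and let $t$ be the number of its terms of even order. By Lemmas~\ref{tower}(2) and~\ref{bry}, $G$ has an element of order $2^t$, so $t\le\tau(G)$. The product $H$ of the other terms has odd order, and Lemma~\ref{tower} gives $h(H)\ge h(G)-2t$. Therefore
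$$h(G)\le3\tau(H)+1+2t\le5\tau(G)+1.\eqno\qed$$

\end{document}
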